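\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsmath,amssymb}

\title{Bandwidth and Local Density of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\absolute}[1]{\left|{#1}\right|}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bw}{\operatorname{bw}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
The local density of a graph is a lower bound for its bandwidth. A question that goes back to Feige asks whether the ratio between them is $O(\log n)$ for every graph on $n$ vertices. We show that the answer is negative, and that the largest ratio is $(\log n)^{2-o(1)}$. It is always $O(\log^2 n)$, and for some graphs of degree at most $4$ it is $\Omega(\log^2 n/\log\log n)$. The upper bound comes from a theorem on Lipschitz maps of finite metric spaces into $\Z^d$. In particular it gives a deterministic $O(\log^2 n)$-approximation algorithm for the bandwidth.
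\end{abstract}

\section{Introduction}
\begin{definition}
Let $G=(V,E)$ be a graph on $n$ vertices. The \emph{bandwidth} and the \emph{local density} of $G$ are
\[\bw(G)=\min_{\pi}\max_{uv\in E}\absolute{\pi(u)-\pi(v)},\qquad
D(G)=\max_{v\in V,\ r\ge1}\frac{\absolute{B(v,r)}-1}{2r},\]
where $\pi$ ranges over the bijections $V\to\{1,\ldots,n\}$, and $B(v,r)$ is the set of vertices at distance at most $r$ from $v$.
\end{definition}

An optimal ordering sends $B(v,r)$ into an interval of length $2r\cdot\bw(G)$, so $D(G)\le\bw(G)$. Our subject is how large the ratio $\bw(G)/D(G)$ can be. Two different kinds of graphs are known to make it as large as a constant times $\log n$. One is the bounded degree expanders, whose bandwidth is linear in $n$ and whose local density is $O(n/\log n)$. The other is the Cantor combs of Chung and Seymour \cite{CS89}, which are trees of bounded local density.

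In the other direction, Feige \cite{F00} introduced volume respecting embeddings and used them to prove that the ratio is $O(\log^{3.5}n\sqrt{\log\log n})$. The embeddings of Krauthgamer, Lee, Mendel and Naor \cite{KLMN05} remove the doubly logarithmic factor. The exponent $3.5$ was lowered to $3$ for planar graphs by Rao \cite{R99}, and to $2.5$ for trees by Gupta \cite{G01}. Feige's work left open whether
\begin{equation}\label{question}
\bw(G)=O(D(G)\log n)
\end{equation}
for every graph, see also Linial's survey \cite{Li02}. In this paper we disprove (\ref{question}), and we show that the correct power of the logarithm is $2$.

The upper bound is a case of the following theorem, in which $B(x,r)$ denotes a closed ball.

\begin{thm}\label{Main}
For every $d\ge1$ there is a constant $C_d$ with the following property. Let $(X,\rho)$ be a metric space with $n\ge2$ points, whose nonzero distances are at least $1$, and suppose that
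\begin{equation}\label{growth}
\absolute{B(x,r)}\le Dr^d\qquad\mbox{for all } x\in X,\ r\ge1.
\end{equation}
Then there is a map $\phi:X\to\Z^d$ such that for all $x,y\in X$ and $z\in\Z^d$
\[\norm{\phi(x)-\phi(y)}_\infty\le C_d\log n\cdot\rho(x,y)\qquad\mbox{and}\qquad\absolute{\phi^{-1}(z)}\le C_dD\log n.\]
\end{thm}

\begin{remark}
Replacing each lattice point by a cube that is large enough to hold its fiber, we obtain an injection $X\to\Z^d$ with Lipschitz constant $O_d\big(D^{1/d}(\log n)^{1+1/d}\big)$.
\end{remark}

\begin{thm}\label{Bandwidth}
There are absolute constants $c,C>0$ such that the following holds.
\begin{itemize}
\item[(a)] Every graph $G$ on $n\ge2$ vertices satisfies $\bw(G)\le C\cdot D(G)\log^2n$.
\item[(b)] For every large $n$ there is a connected graph $G$ on $n$ vertices, with degrees at most $4$, such that
\[\bw(G)\ge c\cdot D(G)\,\frac{\log^2n}{\log\log n}.\]
\end{itemize}
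\end{thm}

\begin{cor}\label{Algorithm}
There is a deterministic polynomial time algorithm that finds an ordering of a given graph whose bandwidth is within a factor $O(\log^2n)$ of the optimum.
\end{cor}

The best earlier ratios for general graphs that we know of are $O(\log^3n\sqrt{\log\log n})$, due to Dunagan and Vempala \cite{DV01}, and $O(\log^3n(\log\log n)^{1/4})$, due to Lee \cite{L09}. Both use semidefinite programming. Theorem \ref{Bandwidth}(b) shows that Corollary \ref{Algorithm} is within a factor $\log\log n$ of what any algorithm can guarantee relative to the local density. We do not know how to close this remaining gap between (a) and (b).

The map in Theorem \ref{Main} is a sum of $O(\log n)$ terms, one for each dyadic scale. At each scale we cut $X$ into clusters and give every cluster its own translation, which is damped near its boundary. The damping is adapted to the growth of balls, so that the Lipschitz constants add up to $O(\log n)$. This part follows an idea of Abraham, Bartal and Neiman \cite{ABN11}. The new point is the choice of the translations. If they are all random then the expected size of each fiber is $O(D)$. We fix them one scale at a time, from coarse to fine, by Beck--Fiala rounding \cite{BF81}, and we show that each scale changes these expectations by only $O(D)$.

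For the lower bound we combine the two known examples. Each level of a comb carries subdivided expanders. In any good ordering such an expander sends many disjoint paths across one interval, and the comb forces a copy of the next level to lie inside that interval. Hence the contributions of the levels add up.

\section{Preliminaries and Previous Results}
All logarithms are to base $2$. For a function $\omega$ on a finite set $X$, and $A\subseteq X$, we write $\omega(A)=\sum_{x\in A}\omega(x)$.

The first lemma is a form of the theorem of Beck and Fiala \cite{BF81}, close to the rounding theorem of Karp, Leighton, Rivest, Thompson, Vazirani and Vazirani \cite{K87}. We include the proof.

\begin{lem}\label{rounding}
Let $V_1,\ldots,V_p$ be random vectors in $\R^N$, each taking finitely many values, all of $\ell_1$-norm at most $M$. Then one can choose a value $v_k$ of each $V_k$ so that
\[\Big\|\sum_kv_k-\sum_k\mathbb{E}V_k\Big\|_\infty\le2M.\]
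\end{lem}
\begin{proof}
For every $k$ and every value $v$ of $V_k$ take a variable $x_{k,v}\in[0,1]$, initially equal to the probability that $V_k=v$. We change the variables in rounds, keeping $\sum_vx_{k,v}=1$ for every $k$. A variable is \emph{floating} if it is neither $0$ nor $1$. A coordinate $\lambda$ is \emph{large} if the sum of $\absolute{v(\lambda)}$ over the floating variables $x_{k,v}$ exceeds $2M$.

Suppose that there are $f>0$ floating variables. At most $f/2$ indices $k$ have a floating variable, and fewer than $f/2$ coordinates are large. Freeze the other variables. Require that $\sum_vx_{k,v}=1$ for those $k$, and that $\sum_{k,v}x_{k,v}v(\lambda)$ keeps its value for every large $\lambda$. These are fewer than $f$ equations, and they define a nonempty polytope in $[0,1]^f$. Move to a vertex of it. The number of floating variables drops.

In the end the variables select one value of each $V_k$. A coordinate of $\sum x_{k,v}v$ is unchanged as long as it is large. From the first moment at which it is not large, its total change is at most $2M$.
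\end{proof}

To apply Lemma \ref{rounding} to functions on $\Z^d$ we need coordinates in which a spread out function has a small $\ell_1$-norm. For an integer $\tau\ge1$ let $u_\tau$ be the uniform probability distribution on $\{0,\ldots,\tau-1\}$.

\begin{definition}
A function $F$ on $\Z^d$ is \emph{$\tau$-smooth} if $F(y)=f_1(y_1)\cdots f_d(y_d)$, where each $f_i$ is the convolution of $u_\tau*u_\tau$ with a finitely supported probability distribution on $\Z$.
\end{definition}

A $\tau$-smooth function is bounded by $\tau^{-d}$, and its translates are $\tau$-smooth. The coordinates that we use are weighted Faber--Schauder coefficients.

\begin{lem}\label{coefficients}
Let $t$ be a power of $2$. There are linear functionals $e_\lambda$ on the finitely supported functions $F:\Z^d\to\R$, only finitely many of which are nonzero on any given $F$, such that:
\begin{itemize}
\item[(a)] $\norm{F}_\infty\le3^d\max_\lambda\absolute{e_\lambda(F)}$.
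\item[(b)] If $F$ is $\tau$-smooth and $\tau\le t$, then $\sum_\lambda\absolute{e_\lambda(F)}\le(9t/\tau^2)^d$.
\end{itemize}
\end{lem}
\begin{proof}
First let $d=1$. Put $e_{0,y}(F)=F(y)$ for $y\in t\Z$. For $1\le j\le\log t$, $s=2^{-j}t$, and $y$ an odd multiple of $s$, put
\[e_{j,y}(F)=\left(\tfrac32\right)^j\left(F(y)-\frac{F(y-s)+F(y+s)}{2}\right).\]
Let $F_j$ be the piecewise linear interpolant of $F$ at the points of $2^{-j}t\Z$, so that $F_{\log t}=F$ on $\Z$. For $z\in\Z$, the value $F_0(z)$ is a convex combination of two numbers $e_{0,y}(F)$. The difference $F_j(z)-F_{j-1}(z)$ is a single $e_{j,y}(F)$ multiplied by a number in $[0,(2/3)^j]$. Hence
\begin{equation}\label{synthesis}
F(z)=\sum_\lambda c_\lambda(z)e_\lambda(F),\qquad\sum_\lambda\absolute{c_\lambda(z)}\le3,
\end{equation}
with $c_\lambda(z)$ independent of $F$. This proves (a).

Let $\Delta F$ be the first difference and $\Delta^2F$ the centered second difference. If $F$ is $\tau$-smooth then $\norm{\Delta F}_1\le2/\tau$ and $\norm{\Delta^2F}_1\le4/\tau^2$. Comparing $F(y)$ with the average of $F$ on $[y,y+t)$ gives
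\[\sum_{y\in t\Z}F(y)\le\frac1t+\frac2\tau\le\frac{3t}{\tau^2}.\]
Next, $F(y-s)-2F(y)+F(y+s)=\sum_{\absolute{v}<s}(s-\absolute{v})\Delta^2F(y+v)$, and the intervals $(y-s,y+s)$ of one level are disjoint. So level $j$ contributes at most $(3/2)^j\cdot2s/\tau^2=2(3/4)^jt/\tau^2$. The sum over $j\ge1$ is at most $6t/\tau^2$, which proves (b).

For general $d$ take the tensor products of these functionals. Then (a) follows by applying (\ref{synthesis}) in each variable, and the sum in (b) is a product of $d$ one dimensional sums.
\end{proof}

The next lemma is proved by region growing, as in \cite{LR99}. The dependence on the local growth of balls comes from \cite{CKR04} and \cite{FRT04}, and its use for Lipschitz functions from \cite{ABN11}. We need a version that respects an arbitrary weight in all balls at once.

\begin{lem}\label{partition}
Let $(X,\rho)$ be a finite metric space, $\omega:X\to(0,\infty)$, $t>0$ and $\eta\in(0,1)$. Put
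\[\gamma_t(x)=\frac{16}{\eta}\left(1+\log\frac{\absolute{B(x,4t)}}{\absolute{B(x,t/8)}}\right).\]
There is a partition of $X$ into clusters $K$, each contained in a ball of radius $t/2$, and functions $h_K:X\to[0,1]$ that vanish outside $K$, such that:
\begin{itemize}
\item[(a)] $\absolute{h_K(x)-h_K(y)}\le(\gamma_t(x)+\gamma_t(y))\,\rho(x,y)/t$ for all $K$, $x$ and $y$.
\item[(b)] The set $U$ of points at which no $h_K$ equals $1$ satisfies
\[\omega(U\cap B(z,r))\le2\eta\cdot\omega(B(z,r+t))\qquad\mbox{for all } z\in X,\ r\ge0.\]
\end{itemize}
\end{lem}
\begin{proof}
Let $Y_1=X$. As long as $Y_k\neq\emptyset$, choose $v_k\in Y_k$ with the largest $\absolute{B(v_k,t/8)}$, where balls are always taken in $X$. Put
\[\chi_k=\frac{\absolute{B(v_k,2t)}}{\absolute{B(v_k,t/8)}},\qquad
W(r)=\omega(Y_k\cap B(v_k,r))+\frac{\omega(B(v_k,t/2))}{\chi_k}.\]
Then $W(t/2)\le(1+\chi_k)W(t/4)$. Let $p_k$ be the least integer with $(1+\eta)^{p_k}\ge1+\chi_k$, and let $\delta_k=t/(8p_k)$. Since $\log(1+\eta)\ge\eta$, we have
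\begin{equation}\label{width}
\frac{t}{\delta_k}=8p_k\le\frac{16}{\eta}(1+\log\chi_k).
\end{equation}
Divide $[t/4,t/2]$ into $p_k$ equal intervals. One of them, say $[r_k-\delta_k,r_k+\delta_k]$, satisfies $W(r_k+\delta_k)\le(1+\eta)W(r_k-\delta_k)$. Define
\[K_k=Y_k\cap B(v_k,r_k),\qquad A_k=Y_k\cap B(v_k,r_k+\delta_k)\smallsetminus B(v_k,r_k-\delta_k),\]
and $Y_{k+1}=Y_k\smallsetminus K_k$. By the choice of $r_k$,
\begin{equation}\label{annulus}
\omega(A_k)\le\eta\left(\omega(K_k)+\frac{\omega(B(v_k,t/2))}{\chi_k}\right).
\end{equation}
Finally let $g_k(x)=(\rho(x,v_k)-r_k)/\delta_k$ and
\[h_{K_k}=\max\big\{0,\ \min\{1,\,-g_k,\,g_1,\ldots,g_{k-1}\}\big\}.\]
This function vanishes outside $K_k$.

For (a), suppose that $h_{K_k}(x)>h_{K_k}(y)$, so $x\in K_k$. We may assume that $\rho(x,y)\le t$, since $\gamma_t\ge1$. At $y$ the inner minimum is less than $1$, and it is attained by $\pm g_l$ for some $l\le k$. Therefore
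\[h_{K_k}(x)-h_{K_k}(y)\le\rho(x,y)/\delta_l.\]
If $l=k$ then $\rho(x,v_l)\le t/2$. If $l<k$ then $g_l(y)<1$, so $\rho(y,v_l)\le t/2$. In both cases $B(v_l,2t)\subseteq B(x,4t)$. Moreover $x\in Y_l$, so $\absolute{B(x,t/8)}\le\absolute{B(v_l,t/8)}$. By (\ref{width}) we get $t/\delta_l\le\gamma_t(x)$.

For (b), note that a point of $K_k$ that is not in $A_1\cup\ldots\cup A_k$ has $h_{K_k}=1$. Thus $U\subseteq\bigcup A_k$. The centers are more than $t/4$ apart, so the balls $B(v_k,t/8)$ are disjoint. If $y\in B(v_k,t/2)$ then $B(v_k,t/8)\subseteq B(y,t)\subseteq B(v_k,2t)$. Hence for every $y$
\begin{equation}\label{overlap}
\sum_{k:\ y\in B(v_k,t/2)}\frac1{\chi_k}\le\sum_{k:\ y\in B(v_k,t/2)}\frac{\absolute{B(v_k,t/8)}}{\absolute{B(y,t)}}\le1.
\end{equation}
If $A_k$ meets $B(z,r)$ then $B(v_k,t/2)\subseteq B(z,r+t)$. Sum (\ref{annulus}) over these $k$. The clusters are disjoint, so together with (\ref{overlap}) this gives (b).
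\end{proof}

For the lower bound we need the existence of expanders.

\begin{prop}\label{expanders}
For every large even $m$ there is a $3$-regular graph $H$ on $m$ vertices in which every set $S$ of at most $m/2$ vertices is joined to its complement by at least $\absolute{S}/10$ edges.
\end{prop}
\begin{proof}
See \cite{B88}.
\end{proof}

A ball in $H$ with at most $m/2$ vertices grows by a factor of at least $31/30$ when its radius is increased by one. So the diameter of $H$ is $O(\log m)$.

\section{Proof of the Main Theorem}\label{main_section}
In this section we prove Theorem \ref{Main}. Write $t_i=2^i$, and let $T\ge0$ be the least integer with $Dt_T^d\ge n$. Since $D\ge1$, we have $T\le\lceil\log n\rceil$. Replace $\rho$ by $\min\{\rho,t_T\}$. This preserves the assumptions and only strengthens the conclusion, and now $X$ is a ball of radius $t_T$.

\begin{proof}[Proof of Theorem \ref{Main}]
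\emph{The clusters.} Let $\eta=1/(4\cdot24^d)$ and $\omega_T\equiv1$. For $i=T,\ldots,1$ apply Lemma \ref{partition} with $\omega_i$, $t_i$ and $\eta$. Call the resulting clusters the \emph{clusters of level $i$}, let $U_i$ be the set from part (b), and define
\[\omega_{i-1}=1+8^d\,\omega_i\cdot\mathbf{1}_{U_i}.\]
We also put $U_0=\emptyset$. We claim that
\begin{equation}\label{weights}
\omega_i(B(z,r))\le2Dr^d\qquad\mbox{for } 0\le i\le T,\ z\in X,\ r\ge t_i.
\end{equation}
For $i=T$ this follows from (\ref{growth}). If it holds for $i$, and $r\ge t_{i-1}$, then $t_i\le r+t_i\le3r$, so
\[\omega_{i-1}(B(z,r))\le Dr^d+8^d\cdot2\eta\cdot2D(3r)^d=2Dr^d.\]

For $1\le i\le T+1$ and $x\in X$ let $\tau_i(x)=t_j$, where $j$ is the largest index below $i$ with $x\notin U_j$. If $\tau_i(x)=t_{i-l-1}$ then $x$ belongs to each of the $l$ sets $U_{i-1},\ldots,U_{i-l}$, and therefore $\omega_{i-l-1}(x)\ge8^{dl}$. By (\ref{weights}), a ball of radius $t_i$ contains at most $2\cdot8^{-dl}Dt_i^d$ such points. Hence
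\begin{equation}\label{runs}
\sum_{x\in B(z,t_i)}\left(\frac{t_i}{\tau_i(x)}\right)^{2d}\le\sum_{l\ge0}4^{d(l+1)}\cdot2\cdot8^{-dl}Dt_i^d\le4^{d+1}Dt_i^d.
\end{equation}

\emph{The Lipschitz constant.} To every cluster $K$ of level $i$ we will assign a vector $\xi_{i,K}\in\{0,\ldots,2t_i-2\}^d$. Define
\[s_i(x)=\lfloor h_K(x)\,\xi_{i,K}\rfloor\quad\mbox{for } x\in K,\qquad\phi=s_1+\ldots+s_T,\]
where the integer part is taken in each coordinate. We show that $\phi$ has the required Lipschitz constant for every choice of the vectors.

Let $x\in K$ and $y\in K'$, where $K$ and $K'$ are clusters of level $i$. If $K=K'$ then $\norm{s_i(x)-s_i(y)}_\infty\le2t_i\absolute{h_K(x)-h_K(y)}+1$. If $K\neq K'$ then this norm is at most $2t_i\max\{h_K(x),h_{K'}(y)\}$, while $h_K(y)=h_{K'}(x)=0$. In both cases Lemma \ref{partition}(a) gives, for $x\neq y$,
\[\norm{s_i(x)-s_i(y)}_\infty\le\big(2\gamma_{t_i}(x)+2\gamma_{t_i}(y)+1\big)\rho(x,y).\]
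The logarithms in the definition of $\gamma$ telescope:
\[\sum_{i=1}^T\gamma_{t_i}(x)=\frac{16}{\eta}\left(T+\sum_{i=1}^T\log\frac{\absolute{B(x,2^{i+2})}}{\absolute{B(x,2^{i-3})}}\right)\le\frac{16}{\eta}(T+5\log n).\]
So the Lipschitz constant of $\phi$ is $O_d(\log n)$.

\emph{The fibers.} To begin with, let all the coordinates of all the vectors be independent, where those of $\xi_{i,K}$ have the distribution $u_{t_i}*u_{t_i}$. For $1\le i\le T+1$ let $\kappa_{i,x}$ be the distribution of $s_1(x)+\ldots+s_{i-1}(x)$. The coordinates of this sum are independent, and so are its terms. If $j\ge1$ and $x\notin U_j$, then $s_j(x)$ is one of the vectors $\xi_{j,K}$. Since $u_1$ is a point mass, it follows in all cases that $\kappa_{i,x}$ is $\tau_i(x)$-smooth.

We now fix the vectors of levels $T,T-1,\ldots,1$, in this order. Let $N_i(z)$ be the expected value of $\absolute{\phi^{-1}(z)}$ when the levels above $i$ are fixed and the others are still random. Thus $N_0(z)$ is the actual size of the fiber. By (\ref{runs}) with $i=T+1$,
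\begin{equation}\label{start}
\norm{N_T}_\infty\le\sum_{x\in X}\tau_{T+1}(x)^{-d}\le t_{T+1}^{-d}\sum_{x\in X}\left(\frac{t_{T+1}}{\tau_{T+1}(x)}\right)^{2d}\le4^{d+1}D.
\end{equation}

Suppose that the levels above $i$ are fixed, and let $\psi=s_{i+1}+\ldots+s_T$. For a cluster $K$ of level $i$, and a possible value $\xi$ of its vector, define
\[F_{K,\xi}(z)=\sum_{x\in K}\kappa_{i,x}\big(z-\psi(x)-\lfloor h_K(x)\xi\rfloor\big).\]
Every point belongs to exactly one cluster of level $i$. Therefore $N_i=\sum_K\mathbb{E}F_{K,\xi_{i,K}}$, and once the vectors of level $i$ are fixed we have $N_{i-1}=\sum_KF_{K,\xi_{i,K}}$. Take the functionals of Lemma \ref{coefficients} with $t=t_i$. By part (b) of that lemma, and by (\ref{runs}),
\[\sum_\lambda\absolute{e_\lambda(F_{K,\xi})}\le\sum_{x\in K}\left(\frac{9t_i}{\tau_i(x)^2}\right)^d\le9^d\cdot4^{d+1}D=4\cdot36^dD.\]
Apply Lemma \ref{rounding} to the random vectors $\big(e_\lambda(F_{K,\xi_{i,K}})\big)_\lambda$, one for each $K$. It gives values of the $\xi_{i,K}$ for which $\absolute{e_\lambda(N_{i-1}-N_i)}\le8\cdot36^dD$ for every $\lambda$. By Lemma \ref{coefficients}(a),
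\[\norm{N_{i-1}-N_i}_\infty\le8\cdot108^dD.\]
Adding these bounds to (\ref{start}) we get $\norm{N_0}_\infty\le8\cdot108^d(T+1)D=O_d(D\log n)$.
\end{proof}

\section{The Expander Lemma}
This section describes the building block of the lower bound. Fix a large even $m$ and a graph $H$ as in Proposition \ref{expanders}.

\begin{definition}
For $\ell\ge1$, let $H(\ell)$ be the graph obtained by inserting $\ell$ new vertices into every edge of $H$. The vertices of $H$ are called \emph{nodes}, and the path formed by the $\ell$ new vertices of one edge is called a \emph{strand}. Given a real function $\phi$ on the vertices of a graph, a path \emph{spans} the interval $[a,b]$ if it has a vertex with $\phi\le a$ and a vertex with $\phi\ge b$.
\end{definition}

The strands are pairwise vertex disjoint, and $H(\ell)$ has between $m\ell$ and $3m\ell$ vertices.

\begin{lem}\label{expander_lemma}
The graph $H(\ell)$ has the following properties.
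\begin{itemize}
\item[(a)] A ball of radius $R\ge1$ has $O(Rm/\log m)$ vertices, and at most $5R$ vertices if $R\le\ell$.
\item[(b)] Let $\phi$ be a $1$-Lipschitz real function on $H(\ell)$ which sends at most $(u+1)b$ vertices into any interval of length $u$. If $w\ge2$ and $\ell\ge1400\,wb/m$, then some interval of length $w$ is spanned by at least $m/200$ strands.
\end{itemize}
\end{lem}
\begin{proof}
(a) If $R\le\ell$ then a path of length $R$ meets at most one node, so there are at most $4$ vertices at each distance $1,\ldots,R$ from the center. Otherwise let $p=\lceil R/\ell\rceil$, so that $R\ge p\ell/2$. The ball meets $O(\min\{2^p,m\})$ strands and nodes. It remains to note that $\min\{2^p,m\}/p=O(m/\log m)$.

(b) Let $\mu$ be a median of the values of $\phi$ on the nodes, and let $I=[\mu-w,\mu+w]$.

Suppose first that at least $m/100$ nodes are sent into $I$. They are adjacent to at least $3m/200$ strands, and each of these has a vertex that is sent into $[\mu-2w,\mu+2w]$. The interval $[\mu-3w,\mu+3w]$ receives at most $7wb$ vertices, and hence at most $7wb/\ell\le m/200$ whole strands. So at least $m/100$ strands span $[\mu+2w,\mu+3w]$ or $[\mu-3w,\mu-2w]$. At least half of them span the same one.

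Now suppose that fewer than $m/100$ nodes are sent into $I$. The set $S$ of nodes with $\phi<\mu-w$ satisfies $0.49m\le\absolute{S}\le m/2$. At least $0.049m$ edges of $H$ leave $S$, and at most $0.03m$ of them end at nodes that are sent into $I$. The others end at nodes with $\phi>\mu+w$. Their strands span $[\mu-w+1,\mu+w-1]$, whose length is at least $w$.
\end{proof}

\section{Application to Bandwidth}
We begin with the upper bound.

\begin{proof}[Proof of Theorem \ref{Bandwidth}(a) and Corollary \ref{Algorithm}]
We may assume that $G$ has an edge, so $D(G)\ge1/2$. Let $\rho$ be the graph distance, truncated at $n$. Then $\absolute{B(v,r)}\le4D(G)r$ for all $r\ge1$. Apply Theorem \ref{Main} with $d=1$, and order the vertices by their values under $\phi$, breaking ties arbitrarily. The vertices between the two ends of an edge belong to $O(\log n)$ fibers, each of size $O(D(G)\log n)$. This proves (a).

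For the corollary, recall that $D(G)\le\bw(G)$. It remains to check that the construction of \S\ref{main_section} is efficient. Here $t_T\le2n$. The weights $\omega_i$ are integers of polynomial size, and Lemma \ref{partition} needs only ball counts and comparisons of rational numbers. Every cluster has $O(n)$ possible translations. The functions $\kappa_{i,x}$ and $F_{K,\xi}$ are supported in $[0,4t_T]$, are computed by explicit convolutions, and have rational values with $O(\log^2n)$ bits. Finally, Lemma \ref{rounding} takes polynomially many rounds. Each round asks for a vertex of a polytope whose equations are given by the original data and by the variables already frozen at $0$ or $1$, and this is found by linear programming.
\end{proof}

We turn to the lower bound. Let $m$ be large and even. Fix an integer $g=O(\log m)$ which is at least $\log m$ and at least the diameter of $H$ plus $2$, and put
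\[k=\left\lfloor\frac{\log m}{\log\log m}\right\rfloor,\qquad A=\frac mg,\qquad q=20kg.\]
For large $m$ we have $1\le k\le A$. Let $s_1=1$, and for $j\ge1$ define
\[w_j=8s_j,\quad\ell_j=1400kw_j,\quad r_j=2g\ell_j,\quad L_j=qr_j,\quad s_{j+1}=5L_j.\]

\begin{definition}
Let $G_0$ be a single vertex, which is its \emph{root}. The graph $G_j$ consists of the following parts.
\begin{itemize}
\item A path with vertices $0,1,\ldots,L_j$, called the \emph{spine}. The vertex $0$ is the root.
\item For every positive multiple of $r_j$ on the spine, a copy of $H(\ell_j)$, joined to that vertex by an edge to one of its nodes. These $q$ copies are the \emph{blocks}.
\item For every positive multiple of $s_j$ on the spine, a copy of $G_{j-1}$, joined to that vertex by an edge to its root.
\end{itemize}
The spine together with the blocks is the \emph{frame} of $G_j$.
\end{definition}

The graph $G_j$ is connected and its degrees are at most $4$. Every vertex of a block is within distance $g(\ell_j+1)\le r_j$ of the spine vertex to which the block is attached. By induction, every vertex of $G_j$ is within distance $2L_j$ of the root, and every vertex of an attached copy of $G_{j-1}$ is within distance $s_j$ of the spine vertex to which that copy is attached. Induction also gives
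\begin{equation}\label{mass}
\absolute{G_j}\le As_{j+1}.
\end{equation}
Indeed, this is clear for $j=0$, and for $j\ge1$
\[\absolute{G_j}\le2L_j+3qm\ell_j+\frac{L_j}{s_j}\cdot As_j\le\left(2+\tfrac32+1\right)AL_j.\]

\begin{claim}\label{density_claim}
$D(G_k)=O(A)$.
\end{claim}
\begin{proof}
Fix a ball $B$ of radius $R\ge1$ in $G_k$. Frames and blocks are joined to the rest of the graph by bridges. So the intersection of $B$ with any one of them is contained in a ball of radius $R$ in its own metric.

Consider the frame of a copy of $G_i$. The ball contains at most $2R+1$ of its spine vertices, and meets at most $2R/r_i+1$ of its blocks. If $R\ge r_i$ then these blocks have at most $(3R/r_i)\cdot3m\ell_i=O(AR)$ vertices. If $R<r_i$ then there are at most $3$ of them, and Lemma \ref{expander_lemma}(a) applies. Hence $B$ contains $O(AR)$ vertices of the frame, and at most $18R$ if $R\le\ell_i$.

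Let $j\le k$ be the largest index with $s_j\le2R$. Distinct copies of $G_i$ in $G_k$ are at distance at least $s_{i+1}$, so for every $i\ge j$ the ball meets at most one copy of $G_i$. For $i>j$ we have $R\le\ell_i$, so the frames of these levels contribute at most $18kR$ vertices. The frame of level $j$ contributes $O(AR)$. All the other vertices of $B$ lie in copies of $G_{j-1}$ that are attached to one spine. The ball meets at most $2R/s_j+1\le4R/s_j$ of these copies, and by (\ref{mass}) they contribute at most $4AR$ vertices. Since $k\le A$, the claim follows.
\end{proof}

\begin{claim}\label{bandwidth_claim}
$\bw(G_k)\ge km/200$.
\end{claim}
\begin{proof}
Let $b=\bw(G_k)$. We may assume that $b\le km$. Take an optimal ordering $\pi$ and put $\phi=\pi/b$. Then $\phi$ is $1$-Lipschitz, and it sends at most $b$ vertices into any half open interval of length $1$. We show by induction on $j\ge1$ that for every copy of $G_j$ there is an interval of length at least $1$ which is spanned by at least $jm/200$ vertex disjoint paths of that copy.

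Fix a copy of $G_j$, and let $J$ be the smallest interval that contains the image of its spine. Every point of $J$ is within distance $1$ of that image. The $q$ blocks are sent into the $r_j$-neighborhood of $J$, so
\[qm\ell_j\le(\absolute{J}+2r_j+1)\,km.\]
Since $q\ell_j/k=10r_j$, this gives $\absolute{J}\ge7r_j$. Choose a spine vertex that is sent within distance $1$ of the midpoint of $J$, and a block that is attached within distance $r_j$ of that vertex. The image of this block is within distance $2r_j+1$ of the midpoint, and hence it is contained in $J$. By Lemma \ref{expander_lemma}(b), at least $m/200$ of its strands span an interval $Z\subseteq J$ of length $w_j$. For $j=1$ this is what we need.

Let $j>1$. Choose a spine vertex that is sent within distance $1$ of the midpoint of $Z$, and a copy of $G_{j-1}$ that is attached within distance $s_j$ of that vertex. The image of this copy is within distance $2s_j+1<w_j/2$ of the midpoint, and hence it is contained in $Z$. By the induction hypothesis, at least $(j-1)m/200$ disjoint paths of this copy span an interval $Z'$ of length at least $1$. Necessarily $Z'\subseteq Z$. So the strands that span $Z$ also span $Z'$, and they are disjoint from the copy. This completes the induction.

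For $j=k$ we obtain an interval $[a,a+1]$ that is spanned by at least $km/200$ disjoint paths. Each of them has a vertex that is sent into $(a,a+1]$. Therefore $b\ge km/200$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bandwidth}(b)]
Given a large $n$, let $m$ be the largest even integer with $m^6\le n$. We have $s_{j+1}/s_j=O(k^2g^2)$, which is at most $(\log m)^5$ when $m$ is large. By (\ref{mass}),
\[\absolute{G_k}\le m(\log m)^{5k}\le m^6\le n.\]
Attach a path to the root of $G_k$ to obtain a connected graph $G$ with exactly $n$ vertices and with degrees at most $4$. This does not decrease the bandwidth, and it increases the local density by at most $1$. By Claims \ref{density_claim} and \ref{bandwidth_claim},
\[\frac{\bw(G)}{D(G)}=\Omega\left(\frac{km}{A}\right)=\Omega(kg)=\Omega\left(\frac{\log^2n}{\log\log n}\right).\qedhere\]
\end{proof}

\end{document}
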